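\documentclass[a4paper]{amsart}
\usepackage{amssymb, stmaryrd, hyperref}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qpbar}{\overline{\QQ}_p}
\newcommand{\be}{\mathbf{e}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\smat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\cInd}{c-Ind}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
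\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{assumption}{Assumption}

\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}

\begin{document}

\title{Non-vanishing of cyclotomic twists at non-ordinary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\GL_2$ over an arbitrary number field $F$, with central character of finite order, which is cohomological with all weights at least $4$. We prove that if $p$ splits completely in $F$ and is prime to the level, then $L(\frac12, \pi \otimes \chi) \ne 0$ for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor. For $F = \QQ$ this is a theorem of Rohrlich. For general $F$ it removes, at these primes, the ordinarity hypothesis from the $\GL_2$ case of theorems of Dimitrov--Januszewski--Raghuram and Januszewski.

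The relevant $p$-adic $L$-functions are unbounded, so they are not determined by their values at characters of finite order. We replace them by a polynomial over the Iwasawa algebra, evaluated on a set of points which we show to be Zariski-dense. This also bounds the $p$-adic valuations of the normalised $L$-values, and shows that \emph{both} $p$-adic $L$-functions of a non-ordinary newform have infinitely many zeros.
\end{abstract}

\maketitle

\section{Bounded functions on weight space}\label{sec:bounded}

Let $p$ be a prime and $E \subset \Qpbar$ a finite extension of $\QQ_p$, with ring of integers $\cO$. We write $\Lambda = \cO\llbracket X \rrbracket$, with Gauss norm $\|\cdot\|$, and $\cH$ for the ring of power series over $E$ which converge on the open unit disc. By Weierstrass preparation, every $f \in \Lambda[\frac1p]$ satisfies
\begin{equation}\label{eq:weierstrass}
 |f(\zeta - 1)| \longrightarrow \|f\| \quad \text{as the order of $\zeta \in \mu_{p^\infty}$ tends to infinity.}
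\end{equation}
So a bounded function which is non-zero somewhere is non-zero at almost all of the points $\zeta - 1$. This is the usual way to prove non-vanishing of twisted $L$-values at an ordinary prime. At a non-ordinary prime the $p$-adic $L$-function lies only in $\cH$, where the principle fails, as $\log(1 + X)$ shows. In the first three sections we find a substitute for \eqref{eq:weierstrass}. We then apply it to $\GL_2$ over a number field; the main result is Theorem \ref{thm:main}.

Put $u = 1 + p$ if $p$ is odd and $u = 5$ if $p = 2$, so that $\ZZ_p^\times = \Delta \times u^{\ZZ_p}$ with $\Delta$ finite. We fix a character $\delta$ of $\Delta$. If $\psi$ is a continuous character of $\ZZ_p^\times$ with $\psi|_\Delta = \delta$, we write $f(\psi) = f(\psi(u) - 1)$ for $f \in \cH$. For $\chi$ of finite order and $j \in \ZZ$, let $(\chi, j)$ be the character $a \mapsto \chi(a)a^j$. Given a finite set $I \subset \ZZ$ and $n \ge 1$, we define
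\[ \Xi_n(I) = \{ \psi = (\chi, j) : \psi|_\Delta = \delta,\ j \in I,\ \text{$\chi(u)$ has order $p^n$} \}. \]
Here $\chi$ has conductor $p^N$, where $N = N(n)$ is $n + 1$ if $p$ is odd and $n + 2$ if $p = 2$. The polynomial
\[ \Psi_n = \prod_{j \in I} \Phi_{p^n}\big(u^{-j}(1 + X)\big) \]
is a unit times a distinguished polynomial. Its zeros are simple, and they are the points of $\Xi_n(I)$. Hence an element of $p^{-c}\Lambda$ which vanishes on $\Xi_n(I)$ lies in $\Psi_n \cdot p^{-c}\Lambda$.

\begin{definition}
A \emph{datum} is a triple $(I, \alpha, \beta)$, where $I$ is a set of $h \ge 1$ consecutive integers containing $0$, and $\alpha, \beta \in \cO$ satisfy $v_p(\alpha\beta) = h$. It is \emph{ordinary} if $\alpha$ or $\beta$ is a unit, \emph{dihedral} if $\alpha + \beta = 0$, and \emph{generic} otherwise. Two data are \emph{proportional} if $\{\alpha', \beta'\} = \{c\alpha, c\beta\}$ for some $c \in \cO^\times$.
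\end{definition}

Given a datum, we abbreviate $\Xi_n(I)$ to $\Xi_n$, and put
\[ A = \begin{pmatrix} \alpha + \beta & -\alpha\beta \\ 1 & 0 \end{pmatrix}, \qquad \be = \begin{pmatrix} 1 \\ 0 \end{pmatrix}, \qquad\text{so that}\qquad A^l \be = \begin{pmatrix} H_l \\ H_{l-1} \end{pmatrix}, \]
where $H_l = \alpha^l + \alpha^{l-1}\beta + \dots + \beta^l$ and $H_{-1} = 0$.

\begin{definition}
An \emph{interpolating sequence} for a function $\ell : \bigcup_{n \ge 1} \Xi_n \to \Qpbar$ is a sequence of column vectors $\xi_n \in \Lambda^2$ such that
\[ \xi_n(\psi) = \ell(\psi)\, A^{n-i}\be \qquad (\psi \in \Xi_i,\ 1 \le i \le n). \]
\end{definition}

Such a sequence determines $\ell$. As $\ell$ varies, the interpolating sequences form an $\cO$-module $\mathcal{S}$. From now on, $\cP$ denotes either the set of even or the set of odd positive integers.

\begin{theorem}\label{thm:factor}
Let $d = 2$ if the datum is generic, and $d = 1$ otherwise. There are integers $n_0$ and $c$, an $\cO$-linear map $\mathcal{S} \to p^{-c}\Lambda^d$, $\xi \mapsto y$, and row vectors $r(\psi) \in \Qpbar^{\,d}$ independent of $\xi$, such that
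\[ \ell(\psi) = r(\psi)\, y(\psi) \qquad (\psi \in \Xi_i,\ i \in \cP,\ i \ge n_0). \]
If $d = 1$, then $0 \le v_p(r(\psi)) \le h$.
\end{theorem}

This is a variant of the factorisations of Pollack \cite{pollack}, Sprung \cite{sprung}, Lei--Loeffler--Zerbes \cite{llz} and B\"uy\"ukboduk--Lei \cite{bl}. We prove it directly, because we shall need precise information about $r(\psi)$.

It is enough to construct $\cO$-linear maps $\xi \mapsto y_n \in p^{-c}\Lambda^d$ for all large $n \in \cP$, with $c$ independent of $n$, such that $r(\psi)y_n(\psi) \to \ell(\psi)$ for each $\psi$. Indeed, $\Lambda$ is compact in the $(p, X)$-adic topology and evaluation at $\psi$ is continuous, so we may take $y$ to be the limit of the $y_n$ along a fixed non-principal ultrafilter.

\begin{proof}[Proof of Theorem \ref{thm:factor} when $d = 1$]
If $\alpha$ is a unit, put $y_n = \alpha^{-n}(\xi_{n,1} - \beta\xi_{n,2})$. Since $H_l - \beta H_{l-1} = \alpha^l$, we can take $r(\psi) = \alpha^i$ for $\psi \in \Xi_i$. The case where $\beta$ is a unit is the same.

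In the dihedral case we follow Pollack. Here $H_l = \alpha^l$ for $l$ even and $H_l = 0$ for $l$ odd, and $\alpha^2 p^{-h}$ is a unit. Put
\[ D_n = \prod_{1 \le l \le n,\ l \notin \cP} \alpha^2 p^{-h}\, \Psi_l. \]
For $n \in \cP$ the series $\xi_{n,1}$ vanishes at the zeros of $D_n$, so $y_n = \xi_{n,1}/D_n$ lies in $\Lambda$. If $\psi \in \Xi_i$ with $i \in \cP$ and $i \le n$, then
\[ \ell(\psi) = y_n(\psi)\, D_i(\psi) \prod_{i < l < n,\ l \notin \cP} p^{-h}\Psi_l(\psi). \]
For $l > i$, the number $p^{-h}\Psi_l(\psi)$ is a product of $h$ terms of the form $\Phi_p(s)/p$ with $s \in u^{p^{l-1}\ZZ}$. It is therefore a unit, and it tends to $1$ as $l \to \infty$. We let $r(\psi)$ be $D_i(\psi)$ times the resulting infinite product. For $l < i$ we have $v_p(\Psi_l(\psi)) = hp^{l-i}$, which gives the bound on $v_p(r(\psi))$.
\end{proof}

\section{Wach modules}

In this section the datum is generic. Let $D$ be the filtered $\varphi$-module over $E$ with basis $d_1, d_2$ defined by
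\[ \varphi \begin{pmatrix} d_1 \\ d_2 \end{pmatrix} = A \begin{pmatrix} d_1 \\ d_2 \end{pmatrix}, \qquad \operatorname{Fil}^0 = D, \quad \operatorname{Fil}^1 = \operatorname{Fil}^h = E d_2, \quad \operatorname{Fil}^{h+1} = 0. \]
The line $E d_2$ is not $\varphi$-stable and both slopes are positive, so $D$ is weakly admissible and absolutely irreducible. By \cite{cf}, we have $D = D_{\mathrm{cris}}(\rho)$ for an absolutely irreducible two-dimensional crystalline representation $\rho$ of $G_{\QQ_p}$ over $E$.

Let $\varphi$ act $E$-linearly on $\cH$ by $\varphi(X) = (1 + X)^p - 1$, and put $q = \varphi(X)/X$. Let $\Ainf = W(\cO_{\CC_p}^\flat)$ and $R = \Ainf \otimes_{\ZZ_p} \cO$. We extend Frobenius and Fontaine's map $\theta$ by $\cO$-linearity to maps $\varphi : R \to R$ and $\theta : R \to \cO_{\CC_p}$. A generator $\varepsilon = (\zeta_n)_{n \ge 0}$ of $\ZZ_p(1)$ gives a $\varphi$-equivariant embedding $\Lambda \hookrightarrow R$, $X \mapsto [\varepsilon] - 1$, under which $\theta\varphi^{-n}(f) = f(\zeta_n - 1)$.

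\begin{proposition}\label{prop:wach}
There are matrices $P \in M_2(\Lambda)$ and $M \in M_2(\cH)$ with the following properties.
\begin{itemize}
 \item[(i)] We have $\det P \in q^h \Lambda^\times$ and $\varphi(M)P = AM$, and $M(0)$ is invertible.
 \item[(ii)] The second row of $\varphi(M)P$ is divisible by $q^h$.
 \item[(iii)] For each choice of $\varepsilon$ there is $S \in M_2(R)$ with $\varphi(S) = PS$ and $\det S \in X^h R^\times$, such that the first row $\omega$ of $M(0)\theta(S)$ is the coordinate vector, in some basis of $\rho$, of a non-zero element of $(\CC_p \otimes_E \rho)^{G_E}$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $\varepsilon$ and a Galois-stable lattice $\rho^\circ \subset \rho$. We recall from \cite[\S\S II.1, II.2, III.4]{berger} that the Wach module $\mathbf{N}(\rho^\circ) \subset R \otimes_{\cO} \rho^\circ$ is free of rank $2$ over $\Lambda$ and stable under $\varphi$; that $D \subset \cH \otimes_\Lambda \mathbf{N}(\rho^\circ)$, compatibly with the embeddings of both sides in $\widetilde{B}^+_{\mathrm{rig}} \otimes_{\QQ_p} \rho$; and that this inclusion induces an isomorphism $D \cong (\mathbf{N}(\rho^\circ)/X)[\frac1p]$.

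Let $\mathbf{b}$ and $\mathbf{n}$ be bases of $\rho^\circ$ and $\mathbf{N}(\rho^\circ)$, and let $\mathbf{d}$ be the basis $d_1, d_2$, all written as columns. Define $P$, $M$ and $S$ by
\[ \varphi(\mathbf{n}) = P\mathbf{n}, \qquad \mathbf{d} = M\mathbf{n}, \qquad \mathbf{n} = S\mathbf{b}. \]
Then $\varphi(M)P = AM$ and $\varphi(S) = PS$, and $M(0)$ is invertible. The determinant of $\mathbf{N}(\rho^\circ)$ is the Wach module of $\det\rho^\circ$, which is an unramified twist of $\cO(-h)$. This module is generated by $X^h$ times a unit of $W(\overline{\mathbb{F}}_p) \otimes \cO$ times a basis of $\det \rho^\circ$, whence the assertions about $\det S$ and $\det P$.

Applying $\varphi^{-1}$ to $\varphi(\mathbf{d}) = AMS\mathbf{b}$ gives $\mathbf{d} = \varphi^{-1}(AM)\varphi^{-1}(S)\mathbf{b}$. The matrix $\varphi^{-1}(S)$ is invertible over $B_{\mathrm{dR}}^+ \otimes_{\QQ_p} E$, and $d_2 \in \operatorname{Fil}^h$. So the second row of $\varphi^{-1}(AM)$ lies in $\operatorname{Fil}^h B_{\mathrm{dR}}^+ \otimes_{\QQ_p} E$. The map $\varphi^{-1} : \cH \to B_{\mathrm{dR}}^+ \otimes_{\QQ_p} E$ is Taylor expansion at the zeros of $q$, so this is (ii).

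The row $\omega$ is the coordinate vector of the image of $d_1$ under $\theta$, which is $G_E$-invariant. It is non-zero because $d_1$ spans $\operatorname{gr}^0 D$, and the Hodge--Tate map $\CC_p \otimes_{\QQ_p} \operatorname{gr}^0 D \to \CC_p \otimes_{\QQ_p} \rho$ is injective and $(\CC_p \otimes_{\QQ_p} E)$-linear. Finally, any other generator of $\ZZ_p(1)$ is $\sigma(\varepsilon)$ for some $\sigma \in G_{\QQ_p}$. Applying $\sigma$ to $\mathbf{d} = MS\mathbf{b}$ shows that (iii) holds for this generator, with the matrix $\sigma(S)$ and the basis $\sigma(\mathbf{b})$.
\end{proof}

The determinant of $\varphi^{n-1}(P)$ has a zero of order $h$ at $\zeta - 1$ for each $\zeta$ of order $p^n$. We perturb this matrix so as to split each such zero into the $h$ simple zeros $\zeta u^j - 1$.

\begin{lemma}\label{lem:perturb}
There are an integer $n_0 \ge 1$ and matrices $P_n \in M_2(\Lambda)$ and $C_n \in M_2(\Lambda[\frac1p])$, for $n \ge n_0$, such that:
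\begin{itemize}
 \item[(a)] $\det P_n \in \Psi_n\Lambda^\times$ and $\|P_n - \varphi^{n-1}(P)\| \to 0$;
 \item[(b)] $P_n$ agrees with $\varphi^{n-1}(P)$ on $\Xi_i$ for $i < n$;
 \item[(c)] the second row of $\varphi^n(M)P_n$ vanishes on $\Xi_n$;
 \item[(d)] $C_n\varphi^n(M) = 1$ on $\Xi_i$ for $i \le n$, and $\|C_n\|$ is bounded.
\end{itemize}
\end{lemma}

\begin{proof}
For $s \in u^{\ZZ_p}$, put
\[ a_s = \prod_{j \in I}\big(s^{-j}(1 + X) - 1\big), \qquad q_s = \prod_{j \in I}\Phi_p\big(s^{-j}(1 + X)\big), \]
so that $a_1 = X^h$ and $q_1 = q^h$. We represent elements of $\cH/(a_s)$ and $\cH/(q_s)$ by polynomials of degree less than $h$ and $h(p-1)$ respectively. The roots of all the $a_s$ and $q_s$ lie in one closed disc of radius less than $1$. By Weierstrass division on this disc, the multiplication tables of the two algebras depend continuously on $s$, and so does the class of any fixed element of $\cH$.

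Now $M$ is invertible modulo $a_1$, and both $a_1$ and $\varphi(M)$ are invertible modulo $q_1$. Hence for $s$ near $1$ we can define polynomial matrices $\widetilde{C}_s$ and $Q_s$, continuous in $s$, by
\[ \widetilde{C}_s \equiv M^{-1} \bmod a_s, \qquad Q_s \equiv a_s^{-1}\varphi(M)^{-1}\smat0001\varphi(M)P \bmod q_s. \]
By Proposition \ref{prop:wach}(ii) we have $Q_1 = 0$. So $\widetilde{P}_s = P - a_sQ_s$ tends to $P$ in the Gauss norm as $s \to 1$. By construction, $\widetilde{P}_s \equiv P \bmod a_s$, and the second row of $\varphi(M)\widetilde{P}_s$ is divisible by $q_s$. In particular $q_s$ divides $\det\widetilde{P}_s$. Once $\|\widetilde{P}_s - P\| < 1$ the quotient is a unit of $\Lambda$, since $\det P$ and $q_s$ have the same Weierstrass degree.

Put $s_n = u^{p^{n-1}}$. Then $\varphi^{n-1}(q_{s_n}) = \Psi_n$, and $\varphi^{n-1}(a_{s_n})$ vanishes on $\Xi_i$ for $i < n$. We may therefore take $P_n = \varphi^{n-1}(\widetilde{P}_{s_n})$ and $C_n = \varphi^n(\widetilde{C}_{s_{n+1}})$.
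\end{proof}

We put $B_n = P_nP_{n-1}\cdots P_{n_0}$, and for $\psi \in \Xi_i$ with $i \ge n_0$ we define
\begin{equation}\label{eq:r}
 r(\psi) = \text{the first row of } \big(\varphi^i(M)B_i\big)(\psi).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:factor} when $d = 2$]
Let $\psi \in \Xi_i$ with $n_0 \le i \le n$. By (c), we have $(\varphi^i(M)B_i)(\psi) = \be\, r(\psi)$. By (b) and the relation $\varphi(M)P = AM$, it follows that
\[ \big(\varphi^n(M)B_n\big)(\psi) = A^{n-i}\be\, r(\psi). \]
Let $b$ be the non-zero column $C_n(\psi)A^{n-i}\be$. Then $B_n(\psi) = b\, r(\psi)$ by (d), while $(C_n\xi_n)(\psi) = b\,\ell(\psi)$. The adjugate of the matrix $b\,r(\psi)$ kills $b$, so $\adj(B_n)C_n\xi_n$ vanishes at $\psi$.

These points $\psi$ are all the zeros of $\det B_n \in \Psi_{n_0}\cdots\Psi_n\Lambda^\times$. Thus $y_n = B_n^{-1}C_n\xi_n$ lies in $\Lambda[\frac1p]^2$, and $\|y_n\| \le \|C_n\|$. Evaluating $B_ny_n = C_n\xi_n$ at $\psi$ gives $r(\psi)y_n(\psi) = \ell(\psi)$.
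\end{proof}

\begin{remark}\label{rem:proportional}
Let $c \in \cO^\times$. If $(\xi_n)$ is an interpolating sequence for $\ell$ with respect to $(I, c\alpha, c\beta)$, then $\smat{c^{-n}}00{c^{1-n}}\xi_n$ is one with respect to $(I, \alpha, \beta)$, for the function equal to $c^{-i}\ell$ on $\Xi_i$. So Theorem \ref{thm:factor} holds for $(I, c\alpha, c\beta)$ with the rows $c^i r(\psi)$, where $r(\psi)$ is the row attached to $(I, \alpha, \beta)$.
\end{remark}

\section{A Zariski-density theorem}

We now take $t \ge 0$ generic data, no two of which are proportional. Let $\rho_1, \dots, \rho_t$ be the associated representations, and $r_1, \dots, r_t$ the rows defined by \eqref{eq:r}. Let $\breve{E} \subset \CC_p$ be the completion of the maximal unramified extension of $E$.

\begin{lemma}\label{lem:periods}
For $1 \le i \le t$, let $\omega_i \in \CC_p^2$ be the coordinate vector of a non-zero element of $(\CC_p \otimes_E \rho_i)^{G_E}$. For any $e_1, \dots, e_t \ge 0$, the monomials of multidegree $(e_1, \dots, e_t)$ in the entries of $\omega_1, \dots, \omega_t$ are linearly independent over $\breve{E}$.
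\end{lemma}

\begin{proof}
Suppose that $\rho_i \cong \rho_l \otimes \eta$ over $\Qpbar$ for a character $\eta$. Then $\eta$ occurs in $\rho_i \otimes \rho_l^\vee$, so it is crystalline. Comparing Hodge--Tate weights shows that it has weight $0$, and hence is unramified. Thus $\{\alpha_i, \beta_i\} = \{c\alpha_l, c\beta_l\}$, where $c$ is the Frobenius eigenvalue on $D_{\mathrm{cris}}(\eta)$. This forces $i = l$. As $\alpha_i + \beta_i \ne 0$, it also forces $c = 1$, so $\eta$ is trivial.

In particular $\rho_i$ is not induced from a character. It is irreducible, and its projective image is infinite because its Hodge--Tate weights are distinct. So this image is Zariski-dense in $\PGL_2$. By Goursat's lemma and the first paragraph, the projective image of $(\rho_i, \rho_l)$ is dense in $\PGL_2^2$ for $i \ne l$. A subgroup of a finite product of perfect groups which surjects onto each pair of factors is the whole product (cf.~\cite[\S 5.2]{ribet}). Hence $G_{\QQ_p}$ has dense image in $\PGL_2^t$. This group is connected and perfect, so the same holds for $G_E$, and for its inertia subgroup, which contains the commutators.

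It follows that $U = \bigotimes_i \Sym^{e_i}\rho_i$ is absolutely irreducible as a representation of inertia. Up to binomial coefficients, our monomials are the coordinates of the non-zero invariant vector $\bigotimes_i \omega_i^{e_i} \in \CC_p \otimes_E U$. The elements of $\breve{E} \otimes_E U^\vee$ which kill this vector form a proper subspace stable under inertia, and this subspace must be zero.
\end{proof}

\begin{theorem}\label{thm:density}
Let $Y$ be a non-zero polynomial over $\Lambda[\frac1p]$ in $t$ pairs of variables $T_1, \dots, T_t$, homogeneous in each pair. Then there is a constant $C \ge 1$ such that
\[ C^{-1} \le \big|Y\big(\chi; r_1(\chi), \dots, r_t(\chi)\big)\big| \le C \]
for all but finitely many characters $\chi$ of finite order with $\chi|_\Delta = \delta$.
\end{theorem}

Thus every infinite set of points $(\chi, [r_1(\chi)], \dots, [r_t(\chi)])$ is Zariski-dense in the scheme $(\mathbb{P}^1)^t$ over $\Spec\Lambda[\frac1p]$. For $t = 0$ this is contained in \eqref{eq:weierstrass}.

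\begin{proof}
If $\chi(u)$ has order $p^n$, then $r_i(\chi)$ is the first row of $M(0)B_n(\chi)$, formed with the $i$-th datum. This is bounded, which gives the upper bound.

Suppose that the values tend to $0$ along an infinite set of characters. Their absolute values are unchanged if we conjugate $\chi$ by $G_E$, and $G_E$ has finitely many orbits on the generators of $\ZZ_p(1)$. So we may assume that the characters are $\chi_n$, for $n$ in an infinite set $\Sigma$, where $\chi_n(u) = \zeta_n$ for a single generator $\varepsilon = (\zeta_n)$.

Choose a non-principal ultrafilter on $\Sigma$. The limit of $|x_n|$ along it is a multiplicative seminorm on the ring of bounded sequences $(x_n)_{n \in \Sigma}$ in $\CC_p$. The separated completion of this ring is a valued field $\mathbf{C}$ containing $\CC_p$. We define an $\cO$-algebra map
\[ \kappa : R \to \cO_{\mathbf{C}}, \qquad \kappa(a) = \big(\theta\varphi^{-n}(a)\big)_{n \in \Sigma}. \]
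By \eqref{eq:weierstrass}, we have $|\kappa(f)| = \|f\|$ for $f \in \Lambda$.

We claim that $\kappa(R)$ lies in a closed subfield $L \supset \breve{E}$ of $\mathbf{C}$ which is linearly disjoint from $\CC_p$ over $\breve{E}$. If $x \in \cO_{\CC_p}^\flat$ is non-zero, then $|\kappa([x])| = \lim |x|^{1/p^n} = 1$. Hence $|\kappa(a)| = 1$ for every $a \in \Ainf$ not divisible by $p$. The closure $L_0$ of the fraction field of $\kappa(\Ainf)$ is therefore discretely valued, with uniformiser $p$. As $\kappa$ is injective on $\Ainf$, the field $L_0$ contains all roots of unity of order prime to $p$, so it contains $\breve{\QQ}_p$. Put $L = L_0E$. An Eisenstein polynomial for $\breve{E}/\breve{\QQ}_p$ is still Eisenstein over $L_0$, so $|L^\times| = |\breve{E}^\times|$. Consequently every finite-dimensional $\breve{E}$-subspace of $L$ has an orthonormal basis. The reduction of such a basis is linearly independent over $\overline{\mathbb{F}}_p$, which is also the residue field of $\CC_p$. The basis is thus linearly independent over $\CC_p$, and the claim follows.

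Next we show that, for each of our data,
\begin{equation}\label{eq:limit}
 \big(r(\chi_n)\big)_{n \in \Sigma} = \omega g \quad \text{in $\mathbf{C}^2$, for some $g \in \GL_2(L)$,}
\end{equation}
where $\omega$ is as in Proposition \ref{prop:wach}(iii). For $m \ge n_0$, the determinants of $\kappa(\varphi^m S)$ and $\kappa(B_m)$ have absolute value $1$, so
\[ g_m = \kappa(\varphi^m S)^{-1}\kappa(B_m) \]
lies in $\GL_2(\cO_L)$. Put $\epsilon_m = \sup_{l > m}\|P_l - \varphi^{l-1}(P)\|$, which tends to $0$. From $\varphi(S) = PS$ we get
\[ g_{m+1} - g_m = \kappa(\varphi^{m+1}S)^{-1}\,\kappa(P_{m+1} - \varphi^m P)\,\kappa(B_m), \]
so the $g_m$ converge to some $g \in \GL_2(\cO_L)$. For $n > m$, let $B'_n = \varphi^{n-1}(P)\cdots\varphi^m(P)$. Then $\|B_n - B'_nB_m\| \le \epsilon_m$. Applying $\theta\varphi^{-n}$ to the identity $B'_n\varphi^m(S) = \varphi^n(S)$, we find
\[ \big(B'_n(\chi_n)\big)_{n} \cdot \kappa(\varphi^m S) = \theta(S). \]
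So $(B_n(\chi_n))_n$ lies within $\epsilon_m$ of $\theta(S)g_m$ for every $m$. It is therefore equal to $\theta(S)g$, which proves \eqref{eq:limit}.

Our hypothesis now says that $\kappa(Y)(\omega_1g_1, \dots, \omega_tg_t) = 0$ in $\mathbf{C}$. Since $\kappa$ is injective on $\Lambda$ and the $g_i$ are invertible, $\kappa(Y)(T_1g_1, \dots, T_tg_t)$ is a non-zero polynomial over $L$, homogeneous in each $T_i$. Thus the monomials of some multidegree in the entries of the $\omega_i$ are linearly dependent over $L$. They lie in $\CC_p$, so by linear disjointness they are dependent over $\breve{E}$. This contradicts Lemma \ref{lem:periods}.
\end{proof}

\section{Lattices for \texorpdfstring{$\GL_2(\QQ_p)$}{GL(2)}}\label{sec:local}

We fix an isomorphism $\CC \cong \Qpbar$. Let $k \ge 2$ and $w$ be integers of the same parity with $|w| \le k - 2$, and put
\[ h = k - 1, \qquad m = \tfrac12(w + k - 2), \qquad I = \{m - h + 1, \dots, m\}. \]
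We realise $V = \Sym^{k-2} \otimes \det^{m-h+1}$ on the polynomials $Q(z)$ of degree less than $h$, in such a way that $\smat ab01 Q(z) = a^mQ((z - b)/a)$. For $j \in I$, the matrix $\smat a001$ acts on $z^{m-j}$ by $a^j$.

Let $\pi$ be an infinite-dimensional unramified irreducible representation of $\GL_2(\QQ_p)$, defined over $E$, with Satake parameters $p^{-m-1/2}\alpha$ and $p^{-m-1/2}\beta$. We suppose that $(I, \alpha, \beta)$ is a datum, and we put $W = \pi \otimes_E V$.

\begin{theorem}[\cite{bb, cdp}]\label{thm:norm}
The space $W$ has a $\GL_2(\QQ_p)$-invariant norm.
\end{theorem}

In the ordinary case this is elementary, since $W$ embeds in the continuous induction of a unitary character of the Borel subgroup. Otherwise $W$ is the space of locally algebraic vectors in the unitary Banach representation attached to an irreducible crystalline representation \cite[Theorems 1.1 and 1.3]{cdp}; the case $\alpha \ne \beta$ goes back to \cite{bb}.

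\begin{proposition}[Vign\'eras \cite{vigneras}]\label{prop:lattice}
There is a $\GL_2(\QQ_p)$-stable $\cO$-submodule $\Theta$ spanning $W$ which has a resolution
\[ 0 \to \cInd_{K_1}^{\GL_2(\QQ_p)} L_1 \to \cInd_{K_0}^{\GL_2(\QQ_p)} L_0 \to \Theta \to 0, \]
where the $K_i$ are open and compact modulo the centre, and the $L_i$ are finite free $\cO$-modules.
\end{proposition}

\begin{proof}
Let $K_0$ and $K_1$ be the stabilisers of a vertex and an adjacent edge of the tree. By \cite[Theorem II.3.1]{ss}, the space $W$ has a resolution by oriented chains on the tree, with coefficients $W_0 \supset W_1$. Here $W_i$ is the tensor product of $V$ with the invariants in $\pi$ of the first congruence subgroup ($i = 0$) or of the pro-$p$ Iwahori subgroup ($i = 1$). Let $L_i$ be the unit ball of $W_i$ for an invariant norm, twisted by the orientation character if $i = 1$. Let $\Theta$ be the image of $\cInd L_0$. A finitely supported $1$-chain with integral boundary is itself integral, as one sees by removing the extreme edges of its support one at a time. This gives exactness.
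\end{proof}

We identify $\pi \otimes_E \Qpbar$ with its Kirillov model for the standard additive character $e_p$ of $\QQ_p$, which has kernel $\ZZ_p$. For $\psi = (\chi, j) \in \Xi_n$ with $\chi$ of conductor $p^N$, let $f_\chi$ be the function equal to $\chi(p^Ny)$ for $y \in p^{-N}\ZZ_p^\times$ and zero elsewhere. We define
\[ x(\psi) = p^{Nm}\tau_\chi\, f_\chi \otimes z^{m-j} \in W \otimes_E \Qpbar, \qquad \tau_\chi = \sum_{a \in (\ZZ/p^N)^\times}\chi(a)^{-1}e_p(a/p^N). \]
For $a \in \ZZ_p^\times$, the matrix $\smat a001$ acts on $x(\psi)$ by $\psi(a)$.

\begin{proposition}\label{prop:sequence}
There are an integer $c$ and an $\cO$-linear map $\Hom_{\cO}(\Theta, \cO) \to \mathcal{S}$ which sends $\lambda$ to an interpolating sequence for the function $\psi \mapsto p^c\lambda(x(\psi))$.
\end{proposition}

\begin{proof}
Let $f_1 \in \pi$ be the spherical vector with $f_1(1) = 1$, which we may assume to be defined over $E$, and let $f_2 = p^{-m-1}\smat{p^{-1}}001 f_1$. Both functions are supported in $\ZZ_p$, so they are fixed by $\smat1{\ZZ_p}01$. If $v_p(y) = l \ge 0$, then
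\[ f_1(y) = p^{-l(m+1)}H_l, \qquad f_2(y) = p^{-l(m+1)}H_{l-1}. \]

Fix $n$, and let $N = N(n)$. Let $\mathcal{F}$ be the space of functions on $\ZZ_p^\times$ which are polynomial of degree less than $h$ on each class modulo $p^N$. For $s = 1, 2$ we define a linear form $\mu_s$ on $\mathcal{F}$ by
\[ \mu_s\big(\mathbf{1}_{a + p^N\ZZ_p}\,Q\big) = p^{Nm}\lambda\Big(\big(\smat{p^N}a01 f_s\big) \otimes Q\Big) = \lambda\Big(\smat{p^N}a01\big(f_s \otimes Q(a + p^Nz)\big)\Big). \]
If $Q$ is $\cO$-valued on $a + p^N\ZZ_p$, then $(h-1)!\,Q(a + p^Nz) \in \cO[z]$. As $\Theta$ is stable under the group, the last expression shows that $p^c\mu_s$ is $\cO$-valued on $\cO$-valued functions, for some $c$ independent of $n$ and $\lambda$.

We extend $\mu_s$ to a measure on $\ZZ_p^\times$ by composing it with the projection $C(\ZZ_p^\times, E) \to \mathcal{F}$ given by interpolation at the points $a + lp^N$, for $0 < a < p^N$ prime to $p$ and $0 \le l < h$. This projection has norm $1$, by Newton's formula. Let $\xi_{n,s} \in \Lambda$ be the series with
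\[ \xi_{n,s}(\psi) = p^c\int_{\ZZ_p^\times}\psi(z)^{-1}z^m\,d\mu_s(z). \]

If $\psi = (\chi, j) \in \Xi_i$ with $i \le n$, then the integrand $\chi(z)^{-1}z^{m-j}$ lies in $\mathcal{F} \otimes \Qpbar$. So the integral is $p^{Nm}\lambda(f \otimes z^{m-j})$, where
\[ f(y) = f_s(p^Ny)\sum_{a \in (\ZZ/p^N)^\times}\chi(a)^{-1}e_p(ay). \]
For $y \in p^{-N}\ZZ_p$ the sum is equal to $p^{n-i}\tau_\chi f_\chi(y)$, and on the support of $f_\chi$ we have $v_p(p^Ny) = n - i$. Hence $p^{Nm}f \otimes z^{m-j}$ is $H_{n-i}\,x(\psi)$ for $s = 1$, and $H_{n-i-1}\,x(\psi)$ for $s = 2$, as required.
\end{proof}

\section{Modular symbols}

Let $F$ be a number field with $\nu$ archimedean places. Let $K_\infty^\circ \subset \GL_2(F \otimes \RR)$ be the identity component of the product of the centre and the standard maximal compact subgroup.

\begin{definition}
Let $k = (k_\sigma)$ be a family of integers indexed by the embeddings $\sigma : F \hookrightarrow \CC$, and let $w \in \ZZ$, with $k_\sigma \equiv w \bmod 2$ and $|w| \le k_\sigma - 2$ for all $\sigma$. A cuspidal automorphic representation $\pi$ of $\GL_2(\bA_F)$ has \emph{weight $(k, w)$} if $\pi_\infty \otimes V^\vee$ has non-zero $(\mathfrak{g}, K_\infty^\circ)$-cohomology, where
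\[ V = \bigotimes_\sigma \Sym^{k_\sigma - 2} \otimes \det{}^{(w + 2 - k_\sigma)/2}. \]
\end{definition}

The central character of $\pi$ is then $|\cdot|^w$ times a character of finite order. The representations with $w = 0$ are exactly the cohomological ones whose central character has finite order. If $F$ is totally real, then every cohomological $\pi$ has a weight in this sense, after a twist by an integer power of $|\cdot|$. For a Dirichlet character $\chi$, we write $L(s, \pi \otimes \chi)$ for the $L$-function of $\pi \otimes (\chi \circ N_{F/\QQ})$, without its archimedean factors. When $w = 0$ its centre is $s = \frac12$.

We fix $\pi$ of weight $(k, w)$, and impose the following condition from here on.

\begin{assumption}
The prime $p$ splits completely in $F$, and $\pi_v$ is unramified for every $v \mid p$.
\end{assumption}

The isomorphism $\CC \cong \Qpbar$ then identifies the embeddings $\sigma$ with the primes $v \mid p$. For each $v$ we define $h_v$, $m_v$, $I_v$, $\alpha_v$ and $\beta_v$ as in \S\ref{sec:local}, taking $E$ large enough. The central character gives $v_p(\alpha_v\beta_v) = h_v$. The sum $\alpha_v + \beta_v$ is an eigenvalue of the operator $p^{m_v}T_v$, which preserves the integral cohomology with coefficients in a lattice of $V^\vee$, so it is integral. Thus $(I_v, \alpha_v, \beta_v)$ is a datum, and we obtain $W_v$, $\Theta_v$ and $x_v(\psi)$. We put
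\[ J = \bigcap_{v \mid p} I_v, \qquad W = \bigotimes_{v \mid p} W_v, \qquad \Theta = \bigotimes_{v \mid p} \Theta_v, \qquad x(\psi) = \bigotimes_{v \mid p} x_v(\psi). \]

The next result is proved by the method of Spie\ss{} \cite{spiess} and Gehrmann \cite{gehrmann}.

\begin{proposition}\label{prop:symbols}
Let $\mathfrak{a}$ run through a set of ideals prime to $p$ which represent the narrow class group of $F$. After enlarging $E$, there are $\lambda_{\mathfrak{a}} \in \Hom_{\cO}(\Theta, \cO)$ such that, for all $n \ge 1$ and $\psi = (\chi, j) \in \Xi_n(J)$,
\[ \sum_{\mathfrak{a}}\psi(N_{F/\QQ}\mathfrak{a})\,\lambda_{\mathfrak{a}}(x(\psi)) = c(\psi)\prod_{v \mid p}p^{N(m_v - j + 1/2)} \cdot L(\tfrac12 - j, \pi \otimes \chi). \]
Here $p^N$ is the conductor of $\chi$, and the numbers $c(\psi)$ are non-zero and have bounded $p$-adic valuation.
\end{proposition}

\begin{proof}
Let $f^p$ be the new vector of $\pi$ at the finite places away from $p$. It is fixed by an open compact subgroup $K^p$ containing $\smat a001$ for every unit id\`ele $a$ away from $p\infty$. Let $\overline{\cX}$ be the Borel--Serre bordification of $\cX = \GL_2(F \otimes \RR)/K_\infty^\circ$. Consider the complex of $\GL_2(F)$-modules
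\[ \mathcal{C} = C_\bullet(\overline{\cX}, \partial\overline{\cX}) \otimes \ZZ\big[\GL_2(\bA_F^{p,\infty})/K^p\big], \]
where $C_\bullet$ denotes smooth singular chains. For an $\cO[\GL_2(F \otimes \QQ_p)]$-module $Z$, let $\mathbb{H}_i(Z)$ be the hyperhomology group $H_i(\GL_2(F), \mathcal{C} \otimes Z)$.

We first check that $\mathbb{H}_i(\Theta)$ is finitely generated over $\cO$. Taking the tensor product of the resolutions in Proposition \ref{prop:lattice}, we may replace $\Theta$ by $\cInd_K L$, where $K$ is open and compact modulo the centre and $L$ is finite over $\cO$. By Shapiro's lemma, the homology is then a finite sum of groups $H_i(\Gamma, C_\bullet(\overline{\cX}, \partial\overline{\cX}) \otimes L)$. Each $\Gamma$ is an extension of an arithmetic subgroup of $\PGL_2(F)$ by a finitely generated abelian group. The components of $\overline{\cX}$ and of $\partial\overline{\cX}$ are contractible and fall into finitely many $\Gamma$-orbits. Their stabilisers have finite index in $\Gamma$ or are polycyclic, so they are of type $FP_\infty$. The finiteness follows.

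Now choose a cocycle $\eta$ of degree $\nu$ in the $(\mathfrak{g}, K_\infty^\circ)$-complex of $\pi_\infty \otimes V^\vee$. Together with $f^p$, it attaches to each $x \in W$ and $g \in \GL_2(\bA_F^{p,\infty})/K^p$ a closed $\nu$-form $\Omega(x, g)$ on $\cX$, and $\gamma^*\Omega(\gamma x, \gamma g) = \Omega(x, g)$ for $\gamma \in \GL_2(F)$. Cusp forms and their derivatives decrease rapidly, so these forms extend smoothly by zero to $\overline{\cX}$. Integration therefore defines an $\cO$-linear map
\[ \textstyle\int : \mathbb{H}_\nu(\Theta) \to \CC \cong \Qpbar. \]
Its image is finitely generated. After enlarging $E$ and rescaling $\eta$, we may assume that the image lies in $\cO$.

Let $\cT \cong \RR_{>0}^\nu$ be the image in $\cX$ of the matrices $\smat y001$ with $y$ in the identity component of $(F \otimes \RR)^\times$. Its closure $\overline{\cT} \cong [0, \infty] \times \RR^{\nu-1}$ has boundary in $\partial\overline{\cX}$. Let $U$ be a torsion-free subgroup of finite index in the totally positive units of $F$, embedded in $\GL_2(F)$ in the same way. It acts freely and cocompactly on $\overline{\cT}$, so there is a fundamental class in $H_\nu(U, C_\bullet(\overline{\cT}, \partial\overline{\cT}))$. Let $a \in (\bA_F^{p,\infty})^\times$ generate $\mathfrak{a}$. For $x \in \Theta^U$, tensoring with $\smat a001 K^p \otimes x$ is a $U$-equivariant map $C_\bullet(\overline{\cT}, \partial\overline{\cT}) \to \mathcal{C} \otimes \Theta$. It carries the fundamental class into $\mathbb{H}_\nu(\Theta)$. Hence
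\[ \lambda_{\mathfrak{a}}(x) = \int_{U \backslash \cT}\Omega\big(x, \smat a001\big) \]
is a linear form on $W^U$ which is $\cO$-valued on $\Theta^U = \Theta \cap W^U$. By the Hahn--Banach theorem over $E$, it extends to an element of $\Hom_{\cO}(\Theta, \cO)$. The vector $x(\psi)$ is $U$-invariant, since elements of $U$ have norm $1$, so the choice of extension does not affect $\lambda_{\mathfrak{a}}(x(\psi))$.

It remains to evaluate the sum. Let $f_{\infty,j} \in \pi_\infty$ be obtained by evaluating $\eta$ on a basis of the tangent space of $\cT$, and pairing with $\bigotimes_v z^{m_v - j} \in V$. Let $\Phi$ be the cusp form $f_{\infty,j} \otimes f^p \otimes \bigotimes_{v \mid p}f_\chi$. Let $\widetilde{\chi}$ be the Hecke character attached to $\chi \circ N_{F/\QQ}$; its restriction to the units at each $v \mid p$ is $\chi^{-1}$. Decomposing the id\`ele class group into narrow classes, we find that the sum is a fixed non-zero multiple of
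\[ \prod_{v \mid p}\big(p^{Nm_v}\tau_\chi\big) \cdot \int_{F^\times \backslash \bA_F^\times}\Phi\smat y001\,\widetilde{\chi}(y)\,|y|^{-j}\,d^\times y. \]
This is Hecke's integral at $s = \frac12 - j$, and it factors into local integrals. Each $v \mid p$ contributes $p^{-Nj}$. The remaining finite places contribute $L(\frac12 - j, \pi \otimes \chi)$, whose Euler factors at $p$ are trivial, times a root of unity and a non-zero constant depending on $j$ and the different. Moreover $\tau_\chi$ is $p^{N/2}$ times a root of unity, since $N \ge 2$ \cite[\S 1.6]{bew}.

The archimedean integral depends only on $\eta$, $j$ and $\chi(-1)$. For each $j \in J$ and each sign, it is a non-zero linear function of the class of $\eta$. This is computed in \cite{hida}, and is the case $\GL_2 \times \GL_1$ of the main theorem of \cite{sun}. We choose $\eta$ at the outset so as to avoid the kernels of these finitely many linear forms.
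\end{proof}

\section{Non-vanishing of twists}

For a Dirichlet character $\chi$ of conductor $p^N$, we define
\[ L^*(\chi) = \prod_\sigma p^{N(w + k_\sigma - 1)/2} \cdot L(\tfrac12, \pi \otimes \chi) \in \CC \cong \Qpbar. \]
No period is needed here, since a constant factor does not affect whether the valuations of these numbers are bounded.

\begin{proposition}\label{prop:dichotomy}
For each choice of $\delta$ and $\cP$, exactly one of the following holds.
\begin{itemize}
 \item[(i)] We have $L(\frac12 - j, \pi \otimes \chi) = 0$ for all but finitely many $(\chi, j) \in \bigcup_{n \in \cP}\Xi_n(J)$.
 \item[(ii)] Outside a finite set of $\chi \in \bigcup_{n \in \cP}\Xi_n(\{0\})$, the numbers $L^*(\chi)$ are non-zero and have bounded $p$-adic valuation.
\end{itemize}
\end{proposition}

\begin{proof}
Throughout, $\psi$ lies in $\Xi_n(J)$ with $n \in \cP$ large. By Theorem \ref{thm:factor} and Proposition \ref{prop:sequence}, for each $v \mid p$ there is an $\cO$-linear map $\operatorname{Col}_v : \Hom_{\cO}(\Theta_v, \cO) \to p^{-c}\Lambda^{d_v}$ such that
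\[ \lambda(x_v(\psi)) = r_v(\psi)\operatorname{Col}_v(\lambda)(\psi). \]

We claim that for every $\lambda \in \Hom_{\cO}(\Theta, \cO)$ there is a tensor $y \in p^{-c'}\bigotimes_v\Lambda^{d_v}$ such that
\[ \lambda(x(\psi)) = \Big\langle \bigotimes_v r_v(\psi),\, y(\psi) \Big\rangle. \]
Here the tensor product is over $\Lambda$, and $c'$ is independent of $\lambda$. We argue by induction on the number of factors, writing $\Theta = \Theta_v \otimes \Theta'$. For $x' \in \Theta'$ we expand
\[ \operatorname{Col}_v\big(\lambda(- \otimes x')\big) = \sum_{l \ge 0}\lambda_l(x')X^l. \]
Each $\lambda_l$ is a linear map $\Theta' \to p^{-c}\cO^{d_v}$. The inductive hypothesis, applied to the components of the $\lambda_l$, gives tensors $y_l$ with uniformly bounded denominators. Then $y = \sum_l X^ly_l$ has the required property.

We apply the claim to the forms $\lambda_{\mathfrak{a}}$ of Proposition \ref{prop:symbols}, noting that $\psi \mapsto \psi(N_{F/\QQ}\mathfrak{a})$ is given by an element of $\Lambda$. Let $v_1, \dots, v_t$ represent the proportionality classes of those $v$ whose datum is generic. Proportional data have the same $h_v$, and hence the same $I_v$, because $w$ is independent of $v$. By Remark \ref{rem:proportional}, we may therefore take $r_v(\psi)$ to be a unit multiple of $r_{v_i}(\psi)$ for $v$ in the class of $v_i$. At the other primes, $r_v(\psi)$ is a non-zero scalar of bounded valuation. We obtain a polynomial $Y$ over $\Lambda[\frac1p]$, homogeneous in each of $t$ pairs of variables, such that
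\[ \prod_{v \mid p}p^{N(m_v - j + 1/2)} \cdot L(\tfrac12 - j, \pi \otimes \chi) = c'(\psi)\,Y\big(\psi; r_{v_1}(\psi), \dots, r_{v_t}(\psi)\big), \]
where $\psi = (\chi, j)$, and the $c'(\psi)$ are non-zero of bounded valuation. For $j = 0$ the left side is $L^*(\chi)$. If $Y = 0$, then (i) holds. If $Y \ne 0$, then (ii) holds by Theorem \ref{thm:density}.
\end{proof}

\begin{theorem}\label{thm:main}
Let $F$ be a number field, and let $\pi$ be a cuspidal automorphic representation of $\GL_2(\bA_F)$ of weight $(k, w)$, with $k_\sigma \ge 3$ for all $\sigma$. Let $p$ be a prime which splits completely in $F$ and above which $\pi$ is unramified. Then
\[ L(\tfrac12, \pi \otimes \chi) \ne 0 \]
for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor. Moreover, the non-zero numbers $L^*(\chi)$ have bounded $p$-adic valuation.

In particular, this holds for the central values of every cohomological $\pi$ with central character of finite order and all weights at least $4$.
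\end{theorem}

\begin{proof}
Let $k_0$ be the smallest of the $k_\sigma$, so that $j_0 = (w + 2 - k_0)/2$ is the smallest element of $J$. If $\pi^u = \pi \otimes |\cdot|^{-w/2}$ is the unitary twist of $\pi$, then
\[ L(\tfrac12 - j_0, \pi \otimes \chi) = L\big(\tfrac{k_0 - 1}{2}, \pi^u \otimes \chi\big). \]
This is non-zero for every $\chi$: by absolute convergence of the Euler product if $k_0 \ge 4$, and by \cite{js} if $k_0 = 3$. Every set $\Xi_n(J)$ contains a character $(\chi, j_0)$, so case (i) of Proposition \ref{prop:dichotomy} never occurs. There are only finitely many choices of $\delta$ and $\cP$, and the theorem follows.
\end{proof}

The bound on valuations has a consequence even for $F = \QQ$.

\begin{corollary}\label{cor:zeros}
Let $f$ be a newform of weight $k \ge 2$ and level prime to $p$, such that $a_p(f)$ is not a $p$-adic unit. For either root $\alpha$ of the Hecke polynomial at $p$, the $p$-adic $L$-function $L_p(f, \alpha)$ has infinitely many zeros on every component of weight space.
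\end{corollary}

\begin{proof}
Let $\pi$ be the representation attached to $f$, normalised so that $w \in \{0, 1\}$. Almost all the $L^*(\chi)$ are non-zero and have bounded valuation. For $k \ge 3$ this is Theorem \ref{thm:main}. For $k = 2$ it follows from Proposition \ref{prop:dichotomy}, since case (i) is excluded by \cite{rohrlich84}.

Let $j = (k + w)/2 - 1$. By the interpolation formula \cite[\S I.14]{mtt}, on a given component the absolute value of $L_p(f, \alpha)$ at $(\chi, j)$ is a positive constant times $|\alpha^{-N}L^*(\chi^{-1})|$, for $\chi$ of conductor $p^N$ with $N$ large. This tends to infinity with $N$. But an element of $\cH$ with finitely many zeros is a polynomial times a unit of $\Lambda$, and so is bounded.
\end{proof}

Earlier results of Mazur, Pollack \cite{pollack} and Lei--Loeffler--Zerbes \cite[\S 3]{llz} give infinitely many zeros for at least one of the two functions, and for both when the two roots are conjugate over the $p$-adic coefficient field.

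\begin{remark}
For $F = \QQ$, the non-vanishing in Theorem \ref{thm:main} is due to Rohrlich \cite{rohrlich84, rohrlich88}, whose analytic proof includes weight $2$. Over a general field he found infinitely many non-vanishing twists by Hecke characters of unrestricted conductor \cite{rohrlich89}, and Kwon and Sun \cite{kwon-sun} treat Hecke characters ramified at a single prime of degree one.

For cyclotomic twists, the closest results are \cite[Theorem A]{djr}, over totally real fields, and \cite[Theorem B]{januszewski}, over any number field. These apply in higher rank, but they require $\pi$ to be ordinary, or nearly ordinary, at every prime above $p$. We have taken from them the use of a non-central critical value in the proof of Theorem \ref{thm:main}; the idea of proving non-vanishing by congruences is attributed in \cite{januszewski} to Greenberg. Factorisations into bounded functions at non-ordinary primes are also known for Bianchi forms \cite{deo} and for certain representations of $\GL_{2n}/\QQ$ \cite{lei-ray}. A factorisation alone does not prevent cancellation among its terms, and it is Theorem \ref{thm:density} which rules this out.

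For holomorphic Hilbert modular forms, a generalisation of Rohrlich's theorem is also stated in the preprint \cite{vanorder}, where it is approached through averages of Rankin--Selberg $L$-values over a CM extension. We have not checked that argument and make no use of it. It does not apply to fields with a complex place.
\end{remark}

\begin{remark}
Our argument does not give Rohrlich's theorem over $F$ in all cases. If some $k_\sigma$ equals $2$, as for an elliptic curve, then $J = \{0\}$, and we obtain only Proposition \ref{prop:dichotomy}: for each $\delta$ and $\cP$, either almost all of the central values vanish, or almost none do. We also say nothing about primes dividing the level, or primes which do not split completely. At a prime $v$ of higher degree, the valuation of $\alpha_v\beta_v$ exceeds the number of critical integers, so one no longer has a datum in the sense of \S\ref{sec:bounded}.
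\end{remark}

\end{document}
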